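\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint,enumerate}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\tN}{\widetilde N}
\newcommand{\oQ}{\overline Q{}^m}
\newcommand{\dif}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{openproblem}{Open Problem}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\title[Weak density and the Hurewicz homomorphism]{Weak density of smooth maps in $W^{s,p}$ and the Hurewicz homomorphism of the target}
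\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N^n$ be a compact manifold and let $s>0$ and $p\ge1$ be such that $sp\ge2$ is an integer. We show that smooth maps are weakly dense in $W^{s,p}(Q^m;N^n)$ whenever the Hurewicz homomorphism of degree $sp$ of some finite covering of $N^n$ has finite kernel, and in particular whenever $\pi_{sp}(N^n)$ is finite. If $\pi_1(N^n)$ is finite, weak density fails in the first degree where this condition is violated. Hence it holds for all $m$ and all integers $sp\ge 2$ exactly when the universal covering has the rational cohomology of a product of odd dimensional spheres. For a single value of $sp$ and a finite fundamental group, the condition is necessary and sufficient when $sp\le4$, when $n\le5$, and for spheres and projective spaces.
\end{abstract}

\maketitle

\section{Introduction}

We study which targets allow Sobolev maps to be approximated by smooth maps of bounded energy. Let $N^n\subset\R^\nu$ be a smooth compact connected manifold without boundary and let $Q^m=(0,1)^m$. For $s>0$ and $1\le p<\infty$, the set $W^{s,p}(Q^m;N^n)$ consists of the maps in $W^{s,p}(Q^m;\R^\nu)$ whose values lie almost everywhere in $N^n$. Writing $k=\floor s$, we use the norm
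\[
\norm u_{W^{s,p}}=\sum_{j=0}^k\norm{D^ju}_{L^p}+\norm{D^{s,p}u}_{L^p},
\quad
D^{s,p}u(x)=\biggl(\int_{Q^m}\frac{\abs{D^ku(x)-D^ku(y)}^p}{\abs{x-y}^{m+(s-k)p}}\dif y\biggr)^{1/p},
\]
the last term of the norm being omitted when $s$ is an integer.

The question of \emph{strong density} of $C^\infty(\oQ;N^n)$ is settled. Density holds if $sp\ge m$ \cite{SU}. If $sp<m$, it holds if and only if $\pi_{\floor{sp}}(N^n)$ is trivial. This is due to Bethuel \cite{B91} for $s=1$, to Bousquet, Ponce and Van Schaftingen \cite{BPV15} for integer $s$, to Brezis and Mironescu \cite{BM15} for $s<1$, and to Detaille \cite{D1} in general. The case of $\floor{sp}$-connected targets and $s\ge1$ had been treated in \cite{BPV13}.

\medskip

Smooth maps are \emph{weakly dense} if every $u\in W^{s,p}(Q^m;N^n)$ is the limit in measure of a sequence in $C^\infty(\oQ;N^n)$ that is bounded in $W^{s,p}$. When $sp$ is not an integer, one meets the same obstruction as for strong density \cite{B91,BPV13}. For integer $sp$, the basic result is due to Haj\l asz \cite{H94} when $s=1$ and to Bousquet, Ponce and Van Schaftingen \cite{BPV13} when $s\ge1$.

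\begin{theorem}\label{thmOld}
Let $s\ge1$ and let $sp<m$ be an integer. If $\pi_j(N^n)$ is trivial for all $j<sp$, then smooth maps are weakly dense in $W^{s,p}(Q^m;N^n)$.
\end{theorem}

Further positive results were obtained by Hang and Lin \cite{HL3} for $s=1$, by Pakzad and Rivi\`ere \cite{PR} in $W^{1,2}$, by Rivi\`ere \cite{R} in $W^{1/2,2}(\Sph^2;\Sph^1)$, and by Hardt and Rivi\`ere \cite{HR15} in $W^{2,2}(B^5;\Sph^3)$. It was conjectured that, on a cube, weak density in $W^{1,p}$ holds for every target and every integer $p$ \cite{B91,HL2}. Bethuel \cite{B20} disproved this in $W^{1,3}(Q^4;\Sph^2)$. Detaille and Van Schaftingen \cite{DV} then found counterexamples for every $s\ge1$ and every integer $sp\ge2$, and showed that $\Sph^n$ is one when $n$ is even and $sp=2n-1$. Recently, Canevari and Orlandi \cite{CO} described the weak closure of smooth maps by the finiteness of a relaxed flat norm of the singular set, for $s=1$, $m=p+1$ and $\pi_1(N^n)$ acting trivially on $\pi_p(N^n)$. Their description does not say for which targets this norm is always finite.

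Our first result removes the connectivity assumption from Theorem~\ref{thmOld}, as well as the restriction on $s$.

\begin{theorem}\label{thmPositive}
Let $s>0$ and $p\ge1$ satisfy $sp\in\{2,\dots,m-1\}$. Assume that $N^n$ has a finite covering $N'$ whose Hurewicz homomorphism
\[
\pi_{sp}(N')\longrightarrow H_{sp}(N';\Z)
\]
has finite kernel. Then for every $u\in W^{s,p}(Q^m;N^n)$ there are $u_i\in C^\infty(\oQ;N^n)$ such that $D^ju_i\to D^ju$ in measure for $0\le j\le k$ and
\[
\limsup_{i\to\infty}\norm{u_i}_{W^{s,p}}\le C\norm u_{W^{s,p}},
\]
where $C$ depends only on $s$, $p$, $m$ and $N^n$.
\end{theorem}

Under the assumption of Theorem~\ref{thmOld}, the Hurewicz homomorphism is an isomorphism. Theorem~\ref{thmPositive} also applies whenever $\pi_{sp}(N^n)$ is finite, whatever the other homotopy groups are. To our knowledge this is new even for $W^{1,4}(Q^5;\Sph^3)$ and $W^{1,4}(Q^5;\Sph^2)$. By the Cartan--Serre theorem, it applies in every degree to compact Lie groups.

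\medskip

We next consider the converse, assuming that $\pi_1(N^n)$ is finite. Let $\tN$ be the universal covering. We call an integer $\ell\ge2$ \emph{exceptional} if the kernel of $\pi_\ell(\tN)\to H_\ell(\tN;\Z)$ is infinite, and we denote by $n_0$ the least integer such that $\pi_{n_0}(N^n)$ is infinite.

\begin{theorem}\label{thmNegative}
Assume that $\pi_1(N^n)$ is finite. Let $s>0$ and $p\ge1$ be such that $sp<m$ is exceptional. Smooth maps are not weakly dense in $W^{s,p}(Q^m;N^n)$ in any of the following cases:
\begin{enumerate}[$(a)$]
\item $sp$ is the smallest exceptional integer;
\item some Whitehead product $[\gamma_1,[\gamma_2,\dots,\gamma_r]\dots]$ of $r\ge2$ elements of $\pi_{n_0}(N^n)$ is an element of infinite order of $\pi_{sp}(N^n)$;
\item $sp\le3n_0-2$, which holds in particular if $sp\le4$;
\item $n\le5$.
\end{enumerate}
\end{theorem}

These two theorems solve the problem for spheres of dimension $n\ge2$. For every $s>0$ and every integer $sp<m$, weak density fails in $W^{s,p}(Q^m;\Sph^n)$ if and only if $n$ is even and $sp=2n-1$. Likewise, the only bad integer is $2r+1$ for $\mathbb{CP}^r$ and $4r+3$ for $\mathbb{HP}^r$. The counterexamples include the range $s<1$, which is not covered by \cite{B20,DV}.

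They also identify the targets with finite fundamental group for which the conjecture mentioned above is true.

\begin{theorem}\label{thmCharacterization}
If $\pi_1(N^n)$ is finite and $m\ge3$, the following are equivalent:
\begin{enumerate}[$(i)$]
\item smooth maps are weakly dense in $W^{s,p}(Q^m;N^n)$ for all $s>0$ and $p\ge1$ such that $sp\ge2$ is an integer;
\item smooth maps are weakly dense in $W^{1,p}(Q^m;N^n)$ for all integers $p\ge1$;
\item no integer smaller than $m$ is exceptional;
\item in degrees at most $m$, the algebra $H^*(\tN;\Q)$ coincides with a free graded commutative algebra.
\end{enumerate}
They hold for every $m$ if and only if $\tN$ has the rational cohomology algebra of a product of odd dimensional spheres.
\end{theorem}

We do not prove the converse of Theorem~\ref{thmPositive} for each degree separately.

\begin{openproblem}
If $\pi_1(N^n)$ is finite, does weak density fail at every exceptional integer $sp<m$?
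\end{openproblem}

A first undecided case is $sp=5$ for the six dimensional flag manifold $SU(3)/T^2$. We also give no necessary condition when $\pi_1(N^n)$ is infinite, and we do not treat $sp=1$ with $s<1$.

\medskip

The proofs use two tools. The \emph{geometric tool} (Proposition~\ref{propConnection}) bounds a connection of the singular set, in the sense of Brezis, Coron and Lieb \cite{BCL}, by the energy. As in \cite{H94,BPV13}, it rests on the averaging idea of Federer and Fleming \cite{FF}, but we average in the domain and at all scales at once. On a generic skeleton of dimension $sp-1$ the map is controlled by a power of its gradient smaller than $sp$, and this makes the sum over the scales converge. The \emph{analytic tool} (Proposition~\ref{propPeriod}) estimates rational homotopy invariants for every $s>0$. It reduces Theorem~\ref{thmNegative} to a problem of branched transport, following Bethuel \cite{B20}.

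\section{Main tools}

From now on $\ell=sp$ is an integer with $2\le\ell<m$, and
\[
\sigma=\min\{s,1\},\qquad q=\ell-\tfrac12 .
\]
The constants $C,c>0$ depend on $s$, $p$, $m$, $N^n$ and on auxiliary objects fixed once for all. Any other dependence is shown by a subscript. We write $\Pi$ for the nearest point projection onto the target, and fix $\iota>0$ much smaller than the radius of a tubular neighborhood on which $\Pi$ is smooth.

We use elementary obstruction theory with coefficients in $G=\pi_\ell(\tN)$. Cubes are oriented by the order of their coordinates. A continuous map $f$ from the $\ell$ dimensional skeleton of a cubical complex into $\tN$ has an \emph{obstruction cocycle} $o(f)$, whose value on an $\ell+1$ dimensional cell $S$ is the class of $f|_{\partial S}$. A homotopy between two such maps $f,f'$ on the $\ell-1$ dimensional skeleton defines a \emph{difference cochain}, whose coboundary is $o(f)-o(f')$.

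Both tools see the Sobolev norm only through a pointwise inequality of the type introduced by Haj\l asz \cite{H96}.

\begin{lemma}\label{lemGauge}
Let $u\in W^{s,p}(Q^m;N^n)$ be continuous on $\oQ\setminus\Sigma$, where $\Sigma$ is closed and negligible. There is a Borel function $g:\oQ\to[0,\infty]$ with $\int g^\ell\le C\norm u_{W^{s,p}}^p$ such that, for $x,y\in\oQ\setminus\Sigma$ and $t>0$,
\begin{gather}
\fint_{Q^m\cap B_t(x)}\abs{u-u(x)}\le(tg(x))^\sigma,\label{eqOnePoint}\\
\abs{u(x)-u(y)}\le C\bigl(\abs{x-y}\max\{g(x),g(y)\}\bigr)^\sigma.\label{eqTwoPoint}
\end{gather}
\end{lemma}

\begin{proof}
If $s<1$, take $g=C(D^{s,p}u)^{1/s}$ and use H\"older's inequality. If $s\ge1$, the Gagliardo--Nirenberg inequality \cite{BM18} gives $\int\abs{Du}^\ell\le C\norm u_{W^{s,p}}^p$. We then take $g=C\cM\abs{Du}$, where $\cM$ is the maximal operator, and use the Poincar\'e inequality and the maximal theorem. In both cases, \eqref{eqTwoPoint} follows from \eqref{eqOnePoint} by averaging over $Q^m\cap B_{\abs{x-y}}(x)$.
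\end{proof}

\begin{lemma}\label{lemMorrey}
If a continuous map $f$ on $[0,1]^{\ell-1}$ satisfies \eqref{eqTwoPoint} for some Borel function $g$, then
\[
\abs{f(x)-f(y)}\le C\bigl(\abs{x-y}^{1/(2q)}\norm g_{L^q}\bigr)^\sigma .
\]
\end{lemma}

\begin{proof}
Take a subcube of side at most $\abs{x-y}$ containing $x$ and $y$. In each of its dyadic subcubes, of side $t$, choose a point where $tg\le t^{1-(\ell-1)/q}\norm g_{L^q}$. Since $1-(\ell-1)/q=1/(2q)$, it suffices to add up \eqref{eqTwoPoint} along the two chains of subcubes shrinking to $x$ and to $y$.
\end{proof}

\subsection{Geometric tool}

When $1/h$ is a positive integer, let $K_h$ be the decomposition of $\oQ$ into cubes of side $h$ and let $K_h^j$ be its $j$ dimensional skeleton. The dual skeleton $T_h$ is the set of points of $\R^m$ with at least $\ell+1$ coordinates in $h(\Z+\frac12)$. It lies at distance at least $h/2$ from $K_h^\ell$, and $T_{h_0}\subset T_h$ when $h_0/h$ is an odd integer. Let $\cR_h$ be the class of smooth maps $u:\oQ\setminus T_h\to N^n$ such that $\abs{D^ju}\dist(\cdot,T_h)^j$ is bounded for each $j$. Since $T_h$ has codimension at least $3$, such a map lifts to $\tN$. We fix a lifting and write $o(u)$ for its obstruction cocycle.

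In this subsection we assume the hypothesis of Theorem~\ref{thmPositive}. Then $G$ is finitely generated. By de Rham's theorem, there is a closed $\ell$-form $\omega$ on $N'$ with values in some $\R^b$, $b\ge0$, whose periods define a homomorphism $\omega:G\to\R^b$ with finite kernel and with image a lattice of full rank. We pull $\omega$ back to $\tN$, where it is bounded. We set
\[
\abs0=0,\qquad\abs\gamma=1+\abs{\omega(\gamma)}\quad\text{for }\gamma\in G\setminus\{0\}.
\]
This function is subadditive.

\begin{proposition}\label{propConnection}
Let $u\in\cR_{h_0}$ and let $h_0/h$ be an odd integer. There is an $\ell$-cochain $\beta$ on $K_h$ with values in $G$ such that $\delta\beta=o(u)$ and
\[
\sum_Fh^{m-\ell}\abs{\beta(F)}\le C\norm u_{W^{s,p}}^p+C_uh,
\]
where $F$ runs over the $\ell$ dimensional faces of $K_h$.
\end{proposition}

\begin{proof}
Let $\Sigma=T_{h_0}$, let $g$ be given by Lemma~\ref{lemGauge}, let $t_j=2^jh$, and let $J$ be the first integer with $t_J>1$.

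\smallskip
\emph{Step 1: a random contraction of the cube.}
For $1\le j\le J$ and $x\in t_j\Z^m\cap\oQ$, choose independent random points $\xi_j(x)$, uniformly distributed in $Q^m\cap B_{t_j}(x)$. Let $Y=K_h\times[0,J]$, the interval being cut at the integers. We parametrize each cell of $Y$ by a unit cube. Let $P:Y\to\oQ$ be affine in each variable on every cell, with values at the vertices given by
\[
P(x,0)=x,\qquad P(x,j)=\xi_j\bigl(t_j\floor{x/t_j}\bigr)\quad(1\le j\le J).
\]
The integer part is taken coordinatewise.

If $j\ge1$ and $y\in K_h\times[j,j+1]$, then $P(y)$ is a convex combination of independent points, and one of the coefficients is at least $2^{-m-1}$. Hence the law of $P(y)$ has density at most $Ct_j^{-m}$. For $j=0$ the density is locally bounded away from $K_h\times\{0\}$. As $\Sigma$ has codimension $\ell+1$, a cube of side $\eta$ in an $\ell$-cell, at a fixed positive distance from $K_h\times\{0\}$, meets $P^{-1}(\Sigma)$ with probability $O(\eta^{\ell+1})$. Letting $\eta\to0$, we see that almost surely $P$ maps the $\ell$ dimensional skeleton of $Y$ into $\oQ\setminus\Sigma$. On this skeleton $f=u\circ P$ is Lipschitz, and it lifts to $\tN$ through the lifting of $u$.

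\smallskip
\emph{Step 2: a bounded cocycle.}
Call an $(\ell-1)$-cell $E$ of $Y$ \emph{good} if $\diam f(E)\le\iota$, and a cell of higher dimension good if all its $(\ell-1)$-faces are good. The other cells are \emph{bad}. Since $\ell\ge2$, the $\ell-1$ dimensional skeleton of a cell is connected. On a good cell, the values of $f$ at the vertices are therefore within $C\iota$ of each other. Interpolating them affinely in each variable and applying $\Pi$, we get a $C$-Lipschitz map $\bar f$. On the good $(\ell-1)$-cells, $H_\theta=\Pi((1-\theta)\bar f+\theta f)$ is a homotopy from $\bar f$ to $f$. The lifting of $f$ determines liftings of $H$ and of $\bar f$, for which we keep the same letters.

Define $a(E)=\int_{[0,1]\times E}H^*\omega$ if $E$ is good, and $a(E)=0$ otherwise. For an $\ell$-cell $F$, put
\[
e(F)=\int_Ff^*\omega-\delta a(F).
\]
If $F$ is good, let $d(F)\in G$ be the difference class of $f$ and $\bar f$ along $H$, so that $\omega(d(F))=e(F)-\int_F\bar f^*\omega$. If $F$ is bad, let $d(F)$ be the image of $e(F)$ under a fixed rounding map $\R^b\to G$, which sends $0$ to $0$ and inverts $\omega$ up to a bounded error. In both cases $\abs{e(F)-\omega(d(F))}\le C$. The cocycle
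\[
z=o(f)-\delta d
\]
has the following properties on each $(\ell+1)$-cell $S$:
\begin{enumerate}[$(i)$]
\item $\abs{z(S)}\le C$;
\item $z(S)=0$ if $S$ is good;
\item $z(S)=0$ if $P|_S$ does not depend on one of the variables.
\end{enumerate}
Indeed, $\omega(o(f))=\delta e$, so $\omega(z)=\delta(e-\omega(d))$ is bounded. If $S$ is good, $z(S)$ is the class of $\bar f|_{\partial S}$, and $\bar f$ is defined on all of $S$. In case $(iii)$, $f$ extends to $S$, so $o(f)(S)=0$. The two faces of $S$ on which the idle variable is constant carry the same map, and their contributions to $\delta d(S)$ cancel. On any other face $F$, the maps $f$, $\bar f$ and $H$ do not depend on the idle variable wherever they are defined. Hence $e(F)=0$ and, if $F$ is good, the sphere defining $d(F)$ extends to $[0,1]\times F$. Thus $d(F)=0$.

Since $P$ is constant on $K_h\times\{J\}$, the cocycle $z$ vanishes there. Writing that $\delta z$ vanishes on $S\times[0,J]$ for each $(\ell+1)$-face $S$ of $K_h$, we obtain $\delta\beta=o(u)$ with
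\begin{equation}\label{eqBeta}
\beta(F)=d(F\times\{0\})+(-1)^{\ell+1}\sum_{j=0}^{J-1}z(F\times[j,j+1]).
\end{equation}

\emph{Step 3: counting bad cells.}
If $\dist(F,\Sigma)\ge C_uh$, then $u$ has oscillation at most $\iota$ on $P(F\times[0,1])$, so $d(F\times\{0\})$ and $z(F\times[0,1])$ vanish. There are at most $C_uh^{\ell+1-m}$ other faces. For them both terms are bounded by $C_u$, because $h\abs{Du}\le C_u$ on $K_h^\ell$. These two terms of \eqref{eqBeta} thus contribute at most $C_uh$ to the sum in the statement.

Let $j\ge1$ and $t=t_j$. On $F\times[j,j+1]$ the map $P$ is $Ct$-Lipschitz with values in $B_{Ct}(x_F)$, where $x_F$ is the center of $F$. By Lemma~\ref{lemMorrey}, there is a constant $\varepsilon>0$ such that $\norm{t\,g\circ P}_{L^q(E)}>2\varepsilon$ on each bad $(\ell-1)$-face $E$ of this cell. Consequently
\[
\int_{E\cap\{t\,g\circ P>\varepsilon\}}(t\,g\circ P)^q\ge\varepsilon^q .
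\]
By Markov's inequality and the bound on the density of $P(y)$,
\[
\operatorname{Prob}\bigl(F\times[j,j+1]\text{ is bad}\bigr)\le Ct^{q-m}\int_{B_{Ct}(x_F)\cap\{tg>\varepsilon\}}g^q .
\]
By $(iii)$, only those faces $F$ matter for which $\floor{x_i/t}$ takes two values at the vertices of $F$, in each of the $\ell$ directions $i$ of $F$. A given point lies in $B_{Ct}(x_F)$ for at most $C(t/h)^{m-\ell}$ such faces. By $(i)$ and $(ii)$, the expectation of $\sum_{j\ge1}\sum_Fh^{m-\ell}\abs{z(F\times[j,j+1])}$ is therefore at most
\[
C\sum_{j\ge1}t_j^{q-\ell}\int_{\{t_jg>\varepsilon\}}g^q
=C\int_{Q^m}g^q\sum_{t_j>\varepsilon/g}t_j^{q-\ell}
\le C\int_{Q^m}g^\ell ,
\]
since $q<\ell$. Some realization of the random points gives the conclusion.
\end{proof}

\subsection{Analytic tool}

In this subsection $N^n$ is simply connected. Let $\phi:(\Lambda V,d)\to\Omega^*(N^n)$ be its real minimal model, where $V=\bigoplus_{j\ge2}V^j$. We use the following facts \cite{Su,FHT}.
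\begin{itemize}
\item There is an isomorphism $V^j\simeq\operatorname{Hom}(\pi_j(N^n),\R)$, and $dV^j$ consists of polynomials without linear term in the generators of degree less than $j$.
\item The map $H^j(N^n;\R)\to V^j$ taking the linear part of a cocycle is dual to the Hurewicz homomorphism.
\item The quadratic part of $d$ is dual, up to signs, to the Whitehead product.
\item Let $B\subset\R^{\ell+1}$ be a ball and let $f:\partial B\to N^n$ be smooth. If a morphism of differential algebras $\Phi:\Lambda V^{<\ell}\to\Omega^*(\overline B)$ restricts to $f^*\phi$ on $\partial B$, then for $w\in V^\ell$,
\begin{equation}\label{eqSullivan}
\pm\langle w,[f]\rangle=\int_B\Phi(dw)-\int_{\partial B}f^*\phi(w).
\end{equation}
\end{itemize}

Given $W\ge\ell$, we say that $w\in V^\ell$ has \emph{weight at most $W$} if the elements $v$ of some homogeneous basis of $V^{<\ell}$ can be given weights $W(v)\ge\deg v$ so that each monomial of $dv$ has total weight at most $W(v)$, and each monomial of $dw$ has total weight at most $W(w)=W$.

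\begin{proposition}\label{propPeriod}
Let $w\in V^\ell$ have weight at most $W$. Let $f:\R^\ell\to\R^\nu$ be continuous and constant outside $[-1,1]^\ell$, with $\dist(f,N^n)\le\iota$. Assume that $H:\R^\ell\to[0,\infty]$ is a Borel function such that
\[
\abs{f(x)-f(y)}\le\iota\quad\text{whenever}\quad\abs{x-y}\max\{H(x),H(y)\}\le2 .
\]
Then
\[
\abs{\langle w,[\Pi\circ f]\rangle}\le C(1+\norm H_{L^\ell})^W .
\]
\end{proposition}

Estimates of this kind are due to Gromov \cite{G} for Lipschitz maps and to Hardt and Rivi\`ere \cite{HR08} in $W^{1,\ell}$. Fractional versions with $s$ close to $1$ were proved in \cite{SV,PS}. To reach small $s$, we locate the set where an extension of $f$ by averages leaves the target, as Bourgain, Brezis and Mironescu \cite{BBM} did for the degree.

\begin{proof}
Let $L=1+\norm H_{L^\ell}$. By a \emph{majorant} we mean a function on $\R^\ell\times(0,\infty)$ of the form
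\[
A(x,t)=\fint_{B_{Ct}(x)}(tH')^q\,\mathbf 1_{\{tH'>1\}},\qquad\text{where }\norm{H'}_{L^\ell}\le CL .
\]
The values of finitely many majorants at points $(x',t')$ with $\abs{x'-x}\le Ct$ and $t/C\le t'\le Ct$ are bounded by a constant times the value of a single majorant at $(x,t)$. We may thus let $A$ change from line to line. With $H^*=(\cM (H')^q)^{1/q}$, H\"older's inequality and the maximal theorem give
\begin{equation}\label{eqMajorant}
A(x,t)^{1/q}\le\min\{tH^*(x),CL\},\qquad\norm{H^*}_{L^\ell}\le CL .
\end{equation}

Let $U(\cdot,t)$ be the convolution of $f$ with a mollifier supported in $B_t$, so that $\abs{DU}\le C/t$. The set $Z=\{\dist(U,N^n)\ge3\iota\}$ is a compact subset of the open half-space, contained in a fixed ball. If $(x,t)\in Z$, then $tH>1$ on a fixed proportion of $B_t(x)$, because $f$ has oscillation at most $\iota$ on $B_t(x)\cap\{tH\le1\}$. Hence $A\ge c$ on $Z$. For each generator $v$, of degree $j\le\ell$, choose a compactly supported form on $\R^\nu$ equal to $\Pi^*\phi(v)$ within distance $4\iota$ of $N^n$. Its pullback $\alpha_v$ by $U$ satisfies $\abs{\alpha_v}\le Ct^{-j}$.

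We correct these forms with the regularized Bogovski\u\i\ operator \cite{CM}. Fix a smooth probability density $\vartheta$ supported in the unit ball centered at $(x,t)=(0,3)$. If $J$ is a smooth closed form of degree $j+1\le\ell$ with compact support, then
\[
\cK J(z)=-\int\vartheta(b)\int_1^\infty\lambda^j\,(z-b)\mathbin{\lrcorner}J\bigl(b+\lambda(z-b)\bigr)\dif\lambda\dif b
\]
is a smooth primitive of $J$, supported in the convex hull of $\supp J\cup\supp\vartheta$. All our forms $J$ will be supported in the convex hull of $Z\cup\supp\vartheta$. The kernel of $\cK$ is then bounded by $C\abs{z-z'}^{-\ell}$. Moreover, for $z=(x,t)$ only points with $\abs{z'-z}\le Ct$ contribute: this is clear for $t\ge1$, and for $t\le1$ the rays point downward in a fixed cone. Let $\psi$ be nondecreasing with $\psi(2A)\le C\psi(A)$, and suppose that $\abs J\le t^{-j-1}\psi(A)$. Treating separately the region $\abs{z'-z}\le t/2$ and enlarging the majorant, we get
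\begin{equation}\label{eqBogovskii}
\abs{\cK J(x,t)}\le C\fint_{B_{Ct}(x)}\int_0^{Ct}\psi(A(x',\tau))\frac{\mathrm d\tau}{\tau^{j+1}}\dif x' .
\end{equation}

By induction on $j=\deg v<\ell$, define
\[
J_v=\Phi(dv)-d\alpha_v,\qquad\Phi(v)=\alpha_v+\cK J_v .
\]
Each $J_v$ is closed and compactly supported, so $\Phi$ is a morphism of differential algebras. We claim that
\begin{equation}\label{eqInduction}
t^j\abs{\cK J_v}\le CL^{W(v)-j}\min\{A,A^{j/q}\}.
\end{equation}

Assume \eqref{eqInduction} in degrees less than $j$, where $j\le\ell$, and expand $\Phi(dv)$. Outside $Z$, the terms containing only forms $\alpha$ cancel $d\alpha_v$. Every other term contains at least one correction. Along a monomial of $dv$, the nonnegative numbers $W(v')-\deg v'$ add up to at most $W(v)-j-1$. Therefore
\begin{equation}\label{eqSource}
t^{j+1}\abs{J_v}\le CL^{W(v)-j}\psi_j(A),\qquad
\psi_j(A)=\begin{cases}A&\text{if }A\le1,\\1+L^{-1}A^{(j+1)/q}&\text{if }A>1.\end{cases}
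\end{equation}
By \eqref{eqMajorant}, splitting the integral at $\tau=L/H^*(x)$,
\begin{equation}\label{eqTop}
\int_0^\infty L^{-1}A(x,\tau)^{(j+1)/q}\frac{\mathrm d\tau}{\tau^{j+1}}\le CH^*(x)^j .
\end{equation}

Suppose that $j<\ell$, so that $j<q$. We bound the right-hand side of \eqref{eqBogovskii}, with $\psi=\psi_j$, in two ways. First, $\psi_j(A)\le CA$ by \eqref{eqMajorant}. Fubini's theorem and the integrability of $\tau^{q-j-1}$ at $0$ then give the bound $Ct^{-j}A$. Second, \eqref{eqTop} and the inequality $\min\{A,1\}\le\min\{(\tau H^*)^q,1\}$ give the bound
\[
C\fint_{B_{Ct}(x)}(H^*)^j\le Ct^{-j}(1+A^{j/q}),
\]
where $A$ is now built from $H^*$. The two bounds together prove \eqref{eqInduction}.

Finally, apply \eqref{eqSullivan} to $\Pi\circ U$ on the boundary of a ball in the open half-space containing $Z$ and $\supp\vartheta$. Since $U$ extends continuously to $t=0$ and to infinity, the class of this map is $\pm[\Pi\circ f]$. By Stokes' formula, \eqref{eqSource} and \eqref{eqTop},
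\[
\abs{\langle w,[\Pi\circ f]\rangle}=\Bigl\lvert\int J_w\Bigr\rvert
\le CL^{W-\ell}\biggl(\iint A\,\frac{\mathrm dx\dif t}{t^{\ell+1}}+\int(H^*)^\ell\biggr).
\]
As $q<\ell$, the double integral is a constant times $\int(H')^\ell$. Both integrals are thus at most $CL^\ell$.
\end{proof}

\section{Weak density}

We start from a dense class of maps with small singular set.

\begin{lemma}[Detaille]\label{lemDense}
The union of the classes $\cR_h$ is strongly dense in $W^{s,p}(Q^m;N^n)$.
\end{lemma}

This is established in the proof of \cite[Theorem~1.2]{D1} and stated after \cite[Definition~1.5]{D2}, for grids in arbitrary position. To align a grid with $Q^m$, refine it by a large odd factor and compose the map with a homothety close to the identity that sends $Q^m$ onto a union of its cubes.

Our constructions are estimated with the next lemma.

\begin{lemma}\label{lemNorm}
Let $\rho:Q^m\to[0,1]$ be $1$-Lipschitz with $\rho^{-\ell}\in L^1$, and let $\lambda\ge0$ be bounded and measurable. If $e$ is smooth on $\{\rho>0\}$ and $\abs{D^je}\le\lambda\rho^{-j}$ for $0\le j\le k+1$, then $e\in W^{s,p}$ and
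\[
\norm e_{W^{s,p}}^p\le C\int_{Q^m}\lambda^p\rho^{-\ell}.
\]
\end{lemma}

\begin{proof}
For $1\le j\le k$, multiply $D^{j-1}e$ by a cut-off function of $\rho/\tau$. The resulting error in the derivative is bounded in $L^1$ by a multiple of $\int_{\{\rho\le2\tau\}}\rho^{-\ell}$, which tends to $0$ with $\tau$. So the classical derivatives of order at most $k$ are weak derivatives, and they satisfy the estimate since $jp\le\ell$.

Suppose that $s>k$. If $\abs{x-y}\le\frac12\max\{\rho(x),\rho(y)\}$, then $\rho\ge\abs{x-y}$ on the segment $[x,y]$. Integrating $D^{k+1}e$ on this segment and using Fubini's theorem, we bound the contribution of these pairs to $\norm{D^{s,p}e}_{L^p}^p$ by $C\int\abs{D^{k+1}e}^p\rho^{(k+1-s)p}$. By the triangle inequality, the other pairs contribute at most $C\int\abs{D^ke}^p\rho^{(k-s)p}$.
\end{proof}

Given $h$, write $x_i=\bar x_i+y_i$, where $\bar x_i$ is a point of $h(\Z+\frac12)$ nearest to $x_i$. Let $\rho_0(x)$ be the $(\ell+1)$-th smallest of the numbers $\abs{y_i}$, which is the distance to $T_h$ in the maximum norm. Let $\rho$ be a regularized distance \cite[Chapter~VI]{St}: it is $1$-Lipschitz, smooth outside $T_h$, and
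\[
c\rho_0\le\rho\le\rho_0/2,\qquad\abs{D^j\rho}\le C_j\rho^{1-j}.
\]
The integral of $\rho^{-\ell}$ over a cube of $K_h$ is at most $Ch^{m-\ell}$. Fix a smooth odd nondecreasing function $\kappa$ that vanishes exactly on $[-\frac12,\frac12]$ and equals $\frac12$ on $[1,\infty)$, and set
\[
\Theta(x)_i=\bar x_i+h\,\kappa\bigl(y_i/\rho(x)\bigr).
\]
The map $\Theta$ is smooth outside $T_h$, preserves each closed face of $K_h$, and satisfies $\abs{D^j\Theta}\le C_jh\rho^{-j}$. At least $m-\ell$ coordinates satisfy $\abs{y_i}\ge\rho_0$, and $\Theta$ sends them to $h\Z$. Hence $\Theta$ takes its values in $K_h^\ell$, and the segment $[x,\Theta(x)]$ avoids $T_h$.

We first cancel the obstruction by inserting dipoles along the connection, following \cite{BCL,B90}.

\begin{proposition}\label{propDipole}
Under the hypothesis of Theorem~\ref{thmPositive}, let $u\in\cR_{h_0}$. For $h_0/h$ odd there are maps $v_h\in\cR_h$ with $o(v_h)=0$ such that, as $h\to0$, the measure of $\{v_h\ne u\}$ tends to zero and
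\[
\limsup_{h\to0}\norm{v_h-u}_{W^{s,p}}\le C\norm u_{W^{s,p}} .
\]
\end{proposition}

\begin{proof}
Let $\Sigma=T_{h_0}$ and let $\beta$ be given by Proposition~\ref{propConnection}. Consider the cubes of $K_h$ that contain a face $F$ with $\beta(F)\ne0$ or lie within distance $h$ of $\Sigma$. There are at most $C_uh^{\ell-m}$ of them. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on their union, supported within distance $h$ of it, and such that $\abs{D^j\chi}\le C_jh^{-j}$. Put
\[
\Psi(x)=x+\chi(x)(\Theta(x)-x).
\]
Then $\Psi$ preserves each face of $K_h$, we have $\abs{D^j\Psi}\le C_jh\rho^{-j}$, and
\[
\dist(\Psi(x),\Sigma)\ge c\bigl(h+\dist(x,\Sigma)\bigr).
\]
By the chain rule, Lemma~\ref{lemNorm} applies to $u\circ\Psi-u$ with
\[
\lambda=C_u\frac h{h+\dist(\cdot,\Sigma)}\,\mathbf 1_{\supp\chi}.
\]
Separating the cubes within distance $Mh$ of $\Sigma$ from the others, we find for every $M\ge1$ that
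\[
\norm{u\circ\Psi-u}_{W^{s,p}}^p\le C_u(M^{\ell+1}h+M^{-p}).
\]
Hence $u\circ\Psi\to u$ strongly as $h\to0$.

Let $F$ be a face with $\beta(F)\ne0$ and let $x_F$ be its center. There is a smooth map $\varphi_F:\R^\ell\to N^n$, equal to $u(x_F)$ outside $(-\frac14,\frac14)^\ell$, whose lifting based at the lifted value of $u(x_F)$ has class $-\beta(F)$, and such that
\[
\abs{D^j\varphi_F}\le C\abs{\beta(F)}^{j/\ell}\qquad(1\le j\le k+1).
\]
Indeed, the deck transformations of $\tN\to N'$ preserve $\abs{\,\cdot\,}$, so we may assume that the base point lies in a fixed compact set. The class $-\beta(F)$ is a sum of at most $C\abs{\beta(F)}$ elements of a fixed finite subset of $G$. These have based representatives with uniformly bounded derivatives, and we place rescaled copies of them side by side.

Let $I$ be the set of directions of $F$ and let $\Omega_F=\Theta^{-1}(x_F)$. The sets $\Omega_F$ are disjoint. Each lies in the cubes containing $F$, so $u\circ\Psi=u(x_F)$ on $\Omega_F$. Define
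\[
v_h=\varphi_F\bigl((y_i/\rho)_{i\in I}\bigr)\quad\text{on }\Omega_F\text{ if }\beta(F)\ne0,
\qquad v_h=u\circ\Psi\quad\text{elsewhere}.
\]
A point of $\Omega_F$ where $\max_{i\in I}\abs{y_i}<\rho/2$ is interior to $\Omega_F$. It follows that $v_h\in\cR_h$. On $K_h^\ell$, the map $v_h$ is obtained from a map homotopic to $u$ by adding the class $-\beta(F)$ on each face $F$. Thus $o(v_h)=o(u)-\delta\beta=0$.

We apply Lemma~\ref{lemNorm} to each function $(v_h-u\circ\Psi)\mathbf 1_{\Omega_F}$, with $\rho/\abs{\beta(F)}^{1/\ell}$ in place of $\rho$ and with $\lambda=C\mathbf 1_{\Omega_F}$. At a given pair of points, at most two of these functions are involved. Therefore
\[
\norm{v_h-u\circ\Psi}_{W^{s,p}}^p\le C\sum_Fh^{m-\ell}\abs{\beta(F)}\le C\norm u_{W^{s,p}}^p+C_uh .
\]
Finally $v_h=u$ outside $\supp\chi$, which has measure at most $C_uh^\ell$.
\end{proof}

The remaining singularities carry no obstruction. We remove them by a version of the shrinking argument of \cite{B91,BPV15,D1}.

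\begin{proposition}\label{propRemoval}
If $v\in\cR_h$ and $o(v)=0$, then $v$ is a strong limit in $W^{s,p}$ of maps in $C^\infty(\oQ;N^n)$.
\end{proposition}

\begin{proof}
The restriction of $v$ to $K_h^\ell$ extends to $K_h^{\ell+1}$, which is $\ell$-connected. So this restriction is homotopic to a constant. Since $v$ is homotopic to $v\circ\Theta$, the same holds for $v$ on $\oQ\setminus T_h$. Given $0<\varepsilon<h/6$, we run this homotopy as $\rho_0$ decreases from $\varepsilon/2$ to $\varepsilon/4$ and then regularize. This gives $\hat v\in C^\infty(\oQ;N^n)$ with $\hat v=v$ on $\{\rho_0\ge\varepsilon\}$.

For $0<\tau<\varepsilon$, let $\rho_\tau$ be a smooth function equal to $\rho$ on $\{\rho\ge\tau\}$, with values in $[\tau/2,\tau]$ elsewhere, and such that $\abs{D^j\rho_\tau}\le C_j\rho_\tau^{1-j}$. Take smooth functions $\chi,\zeta$ with values in $[0,1]$ such that $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, $\zeta=1$ on $[-\frac14,\frac14]$ and $\supp\zeta\subset(-\frac13,\frac13)$. Set
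\[
\Psi_\tau(x)_i=x_i+2\varepsilon\,\chi(\rho_\tau/\varepsilon)\,\zeta(y_i/h)\,\kappa(y_i/\rho_\tau).
\]
This is a smooth map from $\oQ$ to itself that does not decrease any $\abs{y_i}$. It is the identity on $\{\rho\ge2\varepsilon\}$, and elsewhere $\abs{D^j\Psi_\tau}\le C_j\varepsilon\rho_\tau^{-j}$.

If $\tau\le\rho(x)\le\varepsilon$, each $\abs{y_i}\ge\rho_0(x)$ either exceeds $h/4$ or increases by $\varepsilon$. Hence $\rho_0\circ\Psi_\tau\ge\varepsilon$ on $\{\rho\ge\tau\}$. For $j\le k+1$, it follows that $\abs{D^j(\hat v\circ\Psi_\tau)}$ is at most $C_v\rho^{-j}$ on $\{\rho\ge\tau\}$ and at most $C_{\hat v}\rho^{-j}$ elsewhere. By Lemma~\ref{lemNorm},
\[
\norm{\hat v\circ\Psi_\tau-v}_{W^{s,p}}^p\le C_v\int_{\{\rho\le2\varepsilon\}}\rho^{-\ell}+C_{\hat v}\int_{\{\rho\le\tau\}}\rho^{-\ell}.
\]
We choose first $\varepsilon$ and then $\tau$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmPositive}]
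By Lemma~\ref{lemDense}, there are $h_0$ and $u'\in\cR_{h_0}$ with $\norm{u'-u}_{W^{s,p}}\le1/i$. Proposition~\ref{propDipole} gives $v\in\cR_h$ with $o(v)=0$ and $\norm v_{W^{s,p}}\le C\norm{u'}_{W^{s,p}}+1/i$, which coincides with $u'$ outside a set of measure at most $1/i$. The derivatives of $v$ and $u'$ agree almost everywhere outside this set. Proposition~\ref{propRemoval} gives $u_i\in C^\infty(\oQ;N^n)$ with $\norm{u_i-v}_{W^{s,p}}\le1/i$. The sequence $(u_i)$ has the required properties.
\end{proof}

\section{Failure of weak density}

In this section $\pi_1(N^n)$ is finite. We embed the compact manifold $\tN$ in a Euclidean space and denote its minimal model by $(\Lambda V,d)$. Let $w\in V^\ell$ have weight at most $W$, with $W>\ell$, and set
\[
\theta=\ell/W<1,\qquad\mu=\ell+1 .
\]

A \emph{pattern} of integer period $R$ consists of two $R\Z^\mu$-periodic objects. The first is a family of cubes of $\R^\mu$, called \emph{cores}, with disjoint interiors, integer vertices and odd sides. We put $\rho(x)=\abs{x-x_0}_\infty/L$ on a core of center $x_0$ and side $L$, and $\rho=\frac12$ outside the cores. The second is a map $U$ into $\tN$, smooth except at the centers of the cores, such that
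\[
\abs{D^jU}\le C_0\rho^{-j}\qquad(1\le j\le k+1).
\]
Let $K$ be the decomposition of $[0,R]^\mu$ into unit cubes. The \emph{cost} of the pattern is
\[
\inf\Bigl\{R^{-\mu}\sum_F\abs{\beta(F)}^\theta:\ \beta\text{ is a real $\ell$-cochain on $K$ and }\delta\beta=\langle w,o(U)\rangle\Bigr\}.
\]

\begin{proposition}\label{propCriterion}
If there are patterns of arbitrarily large cost with the same constant $C_0$, then smooth maps are not weakly dense in $W^{s,p}(Q^m;N^n)$.
\end{proposition}

The first step below uses the opening technique of Brezis and Li \cite{BL} and the condensation argument of Hang and Lin \cite{HL3}.

\begin{proof}
For an $\ell$-face $F$ of $K$, let $L_F$ be the supremum of $1/\rho$ on $F+[-\frac14,\frac14]^\mu$. On this set $\abs{D\log\rho}\le4$. The integral of $\rho^{-\ell}$ over a core is comparable to its volume. Hence
\begin{equation}\label{eqPatternEnergy}
\int_{[0,R]^\mu}\rho^{-\ell}+\sum_FL_F^\ell\le CR^\mu .
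\end{equation}

\emph{Step 1: the map.}
Fix $y_0\in\tN$ and a smooth map $\varphi:\R^\mu\to\R^\mu$ equal to the identity on $[-2,2]^\mu$ and to $0$ outside $[-3,3]^\mu$. Given a pattern of cost $M$, let $\psi(x')=b+R\varphi(x'/R)$. By averaging, periodicity and \eqref{eqPatternEnergy}, we can choose $b\in[0,R]^\mu$ so that
\[
\int_{[-5R,5R]^\mu}(\rho\circ\psi)^{-\ell}\le CR^\mu .
\]
The map $U\circ\psi$ is constant outside $[-3R,3R]^\mu$. Following a path from this constant to $y_0$, we turn it into a map $U'$ equal to $y_0$ outside $[-5R,5R]^\mu$, with $\abs{D^jU'}\le C(\rho\circ\psi)^{-j}$.

For $x=(x',x'')\in Q^\mu\times Q^{m-\mu}$, set
\[
u_M(x)=U'\bigl((x'-x'_M)/\varepsilon\bigr),\qquad\text{where }\varepsilon R^\mu=M^{-1/2}.
\]
By Lemma~\ref{lemNorm}, $\norm{u_M-y_0}_{W^{s,p}}^p\le CM^{-1/2}$. The same bound holds after composition with the covering map $\pi:\tN\to N^n$. Along a sufficiently sparse sequence of costs $M$, the norms are summable and the points $x'_M$ can be chosen so that the cubes $x'_M+[-5\varepsilon R,5\varepsilon R]^\mu$ are disjoint and contained in $Q^\mu$. Then $u=y_0+\sum(u_M-y_0)$ belongs to $W^{s,p}(Q^m;\tN)$, and $\pi\circ u\in W^{s,p}(Q^m;N^n)$.

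Suppose that a bounded sequence of smooth maps converges in measure to $\pi\circ u$. Their liftings $v_i$ are bounded in $W^{\sigma,\ell/\sigma}$. For $s\ge1$ this follows from the Gagliardo--Nirenberg inequality. For $s<1$ it follows from a result of Mironescu and Van Schaftingen \cite[Section~3.3]{MV}: when $sp>1$ and the covering is compact, the $W^{s,p}$ seminorm of a continuous lifting on a cube is at most a constant times that of the map. A subsequence of $(v_i)$ thus converges in $L^1$ to a lifting $v\in W^{\sigma,\ell/\sigma}$ of $\pi\circ u$.

For each deck transformation $T$, the characteristic function of $\{Tv=u\}$ is a Lipschitz function of $(u,v)$. It lies in $W^{\sigma,\ell/\sigma}$, and is therefore constant since $\ell>1$. So we may assume that $v_i\to u$ in $L^1$. Lemma~\ref{lemGauge} associates with $v_i$ a function $g_i$ such that $\int g_i^\ell\le E$, where $E$ does not depend on $i$.

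\smallskip
\emph{Step 2: a good grid.}
Fix one of the costs $M$. Dilate by $1/\varepsilon$ and translate, so that $u(x)=U(x')$ for $x'\in[-1,R+1]^\mu$, and rescale $g_i$ accordingly. Consider the grids $(K+a')\times\{a''\}$ with $\abs{a'}_\infty\le\frac14$. By Fubini's theorem and Fatou's lemma, one of them, still denoted by $K$, satisfies along a subsequence
\begin{equation}\label{eqGrid}
\int_{K^\ell}g_i^\ell+\int_{K^{\ell-1}}g_i^\ell\le E':=CE/\varepsilon .
\end{equation}

\begin{Claim}
For every $\ell$-face $F$, we have $v_i\to u$ uniformly on $\partial F$. Moreover, given $\eta>0$, for large $i$ we have $\abs{v_i(x)-u(x)}\le C\eta^\sigma$ at every $x\in F$ such that $\dist(x,\partial F)\,g_i(x)\le\eta$.
\end{Claim}

By \eqref{eqOnePoint}, the convergence in $L^1$ and the continuity of $u$ near $F$, for each fixed $\lambda$ we have
\begin{equation}\label{eqUniform}
\sup_{F\cap\{g_i\le\lambda\}}\abs{v_i-u}\to0 .
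\end{equation}
By \eqref{eqGrid}, every ball of radius $t\le1$ in $\partial F$ contains a point where $tg_i\le C(E't)^{1/\ell}$. By Lemma~\ref{lemMorrey}, the maps $v_i$ are equicontinuous on $\partial F$. Together with \eqref{eqUniform}, this gives the first assertion. For the second, let $t=\dist(x,\partial F)$. If $0<t\le t_0$, we compare $x$ with such a point of $\partial F\cap B_{2t}(x)$ using \eqref{eqTwoPoint}, and get
\[
\abs{v_i(x)-u(x)}\le C\bigl(\eta+(E't_0)^{1/\ell}\bigr)^\sigma+\sup_{\partial F}\abs{v_i-u}+CL_Ft_0 .
\]
This suffices once $t_0$ is small. If $t>t_0$, we use \eqref{eqUniform} with $\lambda=\eta/t_0$. The claim is proved.

\smallskip
\emph{Step 3: the lower bound.}
Identify $F$ with $[-\frac12,\frac12]^\ell$. Let $\hat u$ be the composition of $u|_F$ with a fixed Lipschitz map $\R^\ell\to F$ equal to the identity on $F$ and to $0$ outside $[-1,1]^\ell$. Extend $(v_i-u)|_F$ to a continuous function $e$ supported in $[-1,1]^\ell$, such that $\abs e\le\sup_{\partial F}\abs{v_i-u}$ outside $F$. Put
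\[
f=\hat u+e,\qquad H=\frac2\eta\bigl(g_i\mathbf 1_F+L_F\mathbf 1_{[-1,1]^\ell}\bigr).
\]
For a small constant $\eta$ and large $i$, the assumptions of Proposition~\ref{propPeriod} hold. For two points of $F$ this follows from \eqref{eqTwoPoint}. For the other pairs it follows from the claim and from $\abs{D\hat u}\le CL_F$. Hence $\beta(F)=-\langle w,[\Pi\circ f]\rangle$ satisfies
\[
\abs{\beta(F)}^\theta\le C\Bigl(\int_Fg_i^\ell+L_F^\ell\Bigr).
\]
Since $\hat u$ has trivial class, $[\Pi\circ f]$ is the difference class of $v_i$ and $u$ on $F$ along the projected linear homotopy. As $o(v_i)=0$, we obtain $\delta\beta=\langle w,o(U)\rangle$. By \eqref{eqPatternEnergy} and \eqref{eqGrid}, $MR^\mu\le C(E/\varepsilon+R^\mu)$, that is,
\[
M\le C(EM^{1/2}+1).
\]
This is impossible for large $M$.
\end{proof}

To bound the cost from below, we call \emph{charge} of a cube with integer vertices the value of $w$ on the class of $U$ on its boundary.

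\begin{lemma}\label{lemCount}
Let $A_1,\dots,A_J$ be positive numbers, any two of which differ by a factor at least $2$. Assume that for each $i$ there are $N_i$ cubes in $[0,R]^\mu$ with integer vertices, disjoint boundaries and charges at least $A_i$ in absolute value. Then the cost is at least $cR^{-\mu}\sum_iN_iA_i^\theta$.
\end{lemma}

\begin{proof}
Let $\beta$ be admissible. On the boundary of a cube of the $i$-th family, the sum of $\min\{\abs{\beta(F)},A_i\}$ is at least $A_i$. Therefore
\[
\sum_iN_iA_i^\theta\le\sum_F\sum_iA_i^{\theta-1}\min\{\abs{\beta(F)},A_i\}\le C\sum_F\abs{\beta(F)}^\theta ,
\]
because $0<\theta<1$.
\end{proof}

Our first patterns generalize the periodic Whitehead products of Detaille and Van Schaftingen \cite{DV}.

\begin{proposition}\label{propPeriodic}
Let $X=\Sph^{m_1}\times\dots\times\Sph^{m_r}$ have dimension $\ell+1$, and let $X'$ be the complement of its top cell. Assume that a map $X'\to\tN$ sends the attaching map of the top cell to a class $\alpha$, and that $\langle w,\alpha\rangle\ne0$ for some $w\in V^\ell$ of weight at most $\ell+1$. Then smooth maps are not weakly dense in $W^{s,p}(Q^m;N^n)$.
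\end{proposition}

\begin{proof}
Collapsing the boundaries of the unit cubes in each factor $\R^{m_i}$ gives a $\Z^\mu$-periodic map $\R^\mu\to X$, which sends the $\ell$ dimensional skeleton into $X'$. We compose it on this skeleton with the given map, extend radially in each unit cube and regularize. We obtain a $\Z^\mu$-periodic map $U$, smooth except at the centers and homogeneous of degree $0$ near them. All unit cubes have the same nonzero charge. We take them as cores and let $R=2^J$.

For $t=2^i$ with $2\le i\le J$, divide $[0,R]^\mu$ into cubes of side $t$. In each, take the concentric cubes of side $t-2j$ with $1\le j\le t/4$. This gives $N_i=R^\mu t^{-\ell}/4$ cubes, with charge at least $A_i=ct^\mu$ in absolute value. Since $\theta=\ell/\mu$, Lemma~\ref{lemCount} shows that the cost is at least $c(J-1)$. Proposition~\ref{propCriterion} applies.
\end{proof}

When $W>\ell+1$, this count no longer diverges. We then place large charges along thin sheets of many different widths, all crossing the same periodic background.

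\begin{proposition}\label{propSheets}
Assume that $\alpha=[\gamma_1,[\gamma_2,\dots,\gamma_r]\dots]\in\pi_\ell(\tN)$ has infinite order, where $r\ge2$ and $\gamma_i\in\pi_{n_0}(\tN)$. Then smooth maps are not weakly dense in $W^{s,p}(Q^m;N^n)$.
\end{proposition}

\begin{proof}
We have $\ell=r(n_0-1)+1$. Choose $w\in V^\ell$ with $\langle w,\alpha\rangle\ne0$. All generators have degree at least $n_0$, and every monomial of a differential has at least two factors. The weights $W(v)=(\deg v-1)n_0/(n_0-1)$ thus show that $w$ has weight at most $W=rn_0$. Let $n_1=\mu-n_0$ and write $x=(x',x'')\in\R^{n_0}\times\R^{n_1}$.

\smallskip
\emph{Step 1: building blocks.}
Let $b_i:\R^{n_0}\to\tN$ be smooth and $\Z^{n_0}$-periodic, equal to a base point $y_0$ near the boundaries of the unit cubes, and of class $\gamma_i$ on each of them. For odd $L$, let $b_{i,L}(y')=b_i(y'+(\frac12,\dots,\frac12))$ if $\abs{y'}_\infty\le L/2$, and $b_{i,L}=y_0$ elsewhere. Its class is $L^{n_0}\gamma_i$.

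Consider a wedge of spheres indexed by $i=2,\dots,r$, each being $[-1,1]^{n_0}$ with its boundary collapsed. Fix a map $P$ from $\R^{n_1}$ to this wedge that represents the iterated Whitehead product of the inclusions. We take it constant outside a small ball $B_\eta$ and smooth on the preimages of the cubes $(-\frac34,\frac34)^{n_0}$. Put $e_L(y'')=b_{i,L}(LP(y''/L))$ when $P(y''/L)$ lies in the $i$-th sphere. Then $e_L=y_0$ outside $B_{\eta L}$, its derivatives are bounded independently of $L$, and its class is $L^{(r-1)n_0}[\gamma_2,\dots,\gamma_r]$ by multilinearity.

\smallskip
\emph{Step 2: the pattern.}
Let $D\ge9$ be odd, $J=D^{n_1}$ and $R=D^J$. Divide $[0,R]^{n_1}$ into $D^{n_1}$ equal cubes, select the central one, and repeat the operation in each of the others, for $J$ generations in all. At generation $i$, the selected cubes have side $L=D^{J-i}$. The cubes being divided have side $DL$ and fill a proportion $(1-1/J)^{i-1}\ge\frac14$ of $[0,R]^{n_1}$. For each selected cube $S$ of side $L$, cut the sheet $\R^{n_0}\times S$ into cores of side $L$ along the grid $L\Z^{n_0}$. We repeat this family periodically.

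Outside the sheets, set $U(x)=b_1(x')$. Let $\lambda$ be smooth and nondecreasing, with $\lambda(t)=t$ near $0$ and $\lambda(t)=1$ for $t\ge\frac14$. In a core of side $L$, with centered coordinates $y=(y',y'')$, consider the two maps
\[
b_{1,L}\Bigl(\frac{y'}{\lambda(\abs{y''}/L)}\Bigr)\qquad\text{and}\qquad e_L\Bigl(\frac{y''}{\lambda(\abs{y'}/L)}\Bigr).
\]
The first differs from $y_0$ only where $\abs{y'}\le C\abs{y''}$, and the second only where $\abs{y''}\le C\eta\abs{y'}$. For small $\eta$, these two cones meet only at the origin. Let $U$ be given by each map on its cone and by $y_0$ elsewhere.

Near $\abs{y''}_\infty=L/2$ we have $U=b_1(x')$, and near $\abs{y'}_\infty=L/2$ we have $U=e_L(y'')$. So the pieces fit together smoothly. In the core, $\abs{D^jU}\le C(L/\abs y)^j$. We have thus defined a pattern with $C_0$ independent of $D$. On the boundary of a core, $U$ is the Whitehead product of $b_{1,L}$ and $e_L$. The charge of the core is therefore $\pm L^W\langle w,\alpha\rangle$, with the same sign for all cores.

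\smallskip
\emph{Step 3: the cost.}
At generation $i$, let $t=DL$. Consider the products of a cube of the grid $t\Z^{n_0}$ in $[0,R]^{n_0}$ with one of the cubes being divided. In each, take the concentric cubes of side $t-2j$ with $1\le j\le t/4$. Each of these contains at least $cD^{n_0}$ cores of side $L$. Lemma~\ref{lemCount} applies with
\[
A_i=cD^{n_0}L^W,\qquad N_i\ge cR^\mu(DL)^{-\ell}.
\]
Since $W\theta=\ell$ and $n_0\theta=n_0-1+1/r$, the cost is at least
\[
cJD^{n_0\theta-\ell}=cD^{n_1+n_0\theta-\ell}=cD^{1/r}.
\]
We let $D\to\infty$ and apply Proposition~\ref{propCriterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmNegative}]
Since $\ell$ is exceptional, the map $H^\ell(\tN;\R)\to V^\ell$ is not onto. Whatever the choice of generators, some $w\in V^\ell$ therefore satisfies $dw\ne0$.

\smallskip
$(a)$ Choose a basis of $V^{<\ell}$ dual to a family of homotopy classes. As no smaller integer is exceptional, we can add decomposable terms to these generators so that they become closed. Every element of $V^\ell$ then has weight at most $\ell+1$.

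Let $v_1\cdots v_r$ be a monomial of $dw\ne0$ with the least number of factors, repetitions being allowed. Let $m_i=\deg v_i$, and let $\gamma_i$ be the class dual to $v_i$. The $\gamma_i$ define a map on the wedge of the factors of $X=\Sph^{m_1}\times\dots\times\Sph^{m_r}$. We extend it to $X'$ by induction on the number of factors of the cells. The attaching maps are trivial in homology, so each obstruction lies in the Hurewicz kernel in a degree less than $\ell$, and has finite order. Precomposition with the map of degree $\lambda$ on every factor multiplies the obstruction of a cell with $j$ factors by $\lambda^j$. We thus obtain a map $X'\to\tN$ whose restriction to the $i$-th sphere is a positive multiple of $\gamma_i$.

Let $\alpha\in\pi_\ell(\tN)$ be its obstruction on the top cell. If $\alpha$ had finite order, the same argument would give such a map on all of $X$. Let $e_1,\dots,e_r$ be the generators of $H^*(X)$. For some $\lambda>0$, each generator $v$ would pull back to $\lambda\sum_i\langle v,\gamma_i\rangle e_i$ plus products of at least two $e_i$. By the minimality of $r$, the class of $dw$ would pull back to a nonzero multiple of $e_1\cdots e_r$, although $dw$ is exact. So $\alpha$ has infinite order, some element of $V^\ell$ does not vanish on it, and Proposition~\ref{propPeriodic} applies.

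\smallskip
$(b)$ This is Proposition~\ref{propSheets}.

\smallskip
$(c)$ We may assume that $(b)$ does not hold. Since $\ell+1<3n_0$, the polynomial $dw\ne0$ is quadratic, so $w$ does not vanish on some Whitehead product. By Proposition~\ref{propPeriodic} with $r=2$, it suffices to write $dw$ as a polynomial in closed generators.

The generators of degree less than $2n_0-1$ are closed. Others can occur in $dw$ only if $\ell=3n_0-2$, through a sum $\sum a_iv_i$, where $(a_i)$ is a basis of $V^{n_0}$ and $v_i\in V^{2n_0-1}$. Since $w$ vanishes on the triple Whitehead products of elements of $\pi_{n_0}(\tN)$, each $v_i$ vanishes on the double ones. As $dv_i$ is quadratic, this means that $dv_i=0$. We conclude by choosing a basis of $V^{2n_0-1}$ that contains a basis of the kernel of $d$.

\smallskip
$(d)$ Let $b_2$ be the second Betti number of $\tN$. If $b_2\le1$, Poincar\'e duality shows that $\tN$ has the rational cohomology of a sphere, of $\mathbb{CP}^2$ or of $\Sph^2\times\Sph^3$. There is then at most one exceptional integer, and $(a)$ applies.

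Let $b_2\ge2$, and let $Y$ be a wedge of $b_2$ spheres of dimension $2$. The groups $\pi_\ell(Y)\otimes\Q$ form a free graded Lie algebra generated by $\pi_2(Y)$, so they are nonzero and spanned by iterated Whitehead products. If $n=4$, then $\tN$ minus a point is homotopy equivalent to $Y$. By a theorem of Halperin and Lemaire \cite{HaLe}, the inclusion of the complement of a point in a simply connected closed manifold is onto in rational homotopy, unless the rational cohomology is generated by one element. So $(b)$ applies. If $n=5$, then $H^4(\tN;\Q)=0$, and $H^*(Y;\Q)$ is a subalgebra of $H^*(\tN;\Q)$. Simply connected closed manifolds of dimension at most $6$ are formal \cite{NM}, so this inclusion is induced by a map from $\tN$ to the rationalization of $Y$. This map is an isomorphism on $\pi_2\otimes\Q$, and $(b)$ applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCharacterization}]
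Theorem~\ref{thmPositive} and the strong density for $sp\ge m$ show that $(iii)$ implies $(i)$. Together with Theorem~\ref{thmOld} for $s=p=1$, $(i)$ implies $(ii)$. By Theorem~\ref{thmNegative}~$(a)$, $(ii)$ implies $(iii)$.

For the remaining equivalence we use the minimal model over $\Q$. If $(iii)$ holds, we may assume that $d=0$ on $V^{<m}$. In degrees at most $m$, the cohomology is then free on $V^{<m}$ and the closed elements of $V^m$. If instead $\ell<m$ is the smallest exceptional integer, the cohomology is free in degrees at most $\ell$ for the same reason, and a nonzero $dw$ with $w\in V^\ell$ is a relation of degree $\ell+1\le m$ between its generators. Thus $(iii)$ and $(iv)$ are equivalent. Finally, a free graded commutative algebra of finite dimension is an exterior algebra on generators of odd degree.
\end{proof}

\end{document}
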